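\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Vm}{\mathbf{V}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathbf{A}}
\newcommand{\cB}{\mathbf{B}}
\newcommand{\cC}{\mathbf{C}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\ga}{\mathfrak{a}}
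\newcommand{\gb}{\mathfrak{b}}
\newcommand{\cur}{\mathsf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}

\title{Ginzburg--Landau theory for the Ising model above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest-neighbor Ising model on the discrete torus $\Z_n^d$, in any dimension $d\geq5$, at inverse temperature $\beta_c+sn^{-2}$. We prove that there are constants $\cA,\cB,\cC>0$, depending only on $d$, such that for every $s\in\R$ the locally averaged spin multiplied by $n$ satisfies a large deviation principle with speed $n^{d-4}$, governed by the Ginzburg--Landau functional $\int\frac{\cA}2|\nabla f|^2-\frac{\cB s}2f^2+\frac{\cC}4f^4$. The estimate is uniform in the volume and has several consequences on $\Z^d$. Landau's equation of state holds up to a factor $1+o(1)$. The spontaneous magnetization is asymptotic to a constant times $(\beta-\beta_c)^{1/2}$. The surface tension is asymptotic to a constant times $(\beta-\beta_c)^{3/2}$, with the same constant in all directions, so the Wulff crystal converges to a Euclidean ball.
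\end{abstract}

\section{Introduction}

Above its upper critical dimension a lattice model is expected to obey mean-field theory. This expectation has two forms. The first says that the critical exponents, and the critical window of a finite system, are those of the same model on the complete graph. For percolation on the high-dimensional torus, Blanc-Renaudie and Nachmias \cite{BN} recently established it down to the scaling limit. But the complete graph has no geometry, so it says nothing about boundaries, interfaces or droplets. The second form goes back to van der Waals, Landau and Ginzburg. It says that near the critical point the order parameter is a function of position, and that the probability of each profile is governed by an explicit local functional. Here we prove this second form for the nearest-neighbor Ising model in every dimension above the upper critical dimension $4$.

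Throughout the paper $d\geq5$ is fixed. The Ising model gives a configuration $\sigma$ of $\pm1$ spins a probability proportional to $\exp(\beta\sum_{xy}\sigma_x\sigma_y+h\sum_x\sigma_x)$, where the first sum is over nearest-neighbor edges. We write $\beta_c$ for the critical point on $\Z^d$, $V=n^d$ for the volume of $\Z_n^d$, and $B_r=\{-r,\ldots,r\}^d$. The {\bf block field} at scale $L$ is
\begin{equation}\label{eq:block}
\phi_L(x/L)=\frac{L}{|B_r|}\sum_{y\in x+B_r}\sigma_y\,,\qquad r=\lfloor L^{9/10}\rfloor\,,
\end{equation}
extended to be constant on the cube of side $1/L$ centered at $x/L$. Given constants $\cA,\cB,\cC$ we set
\begin{equation}\label{eq:GL}
\F_s(f)=\int\Big(\frac{\cA}2|\nabla f|^2-\frac{\cB s}2f^2+\frac{\cC}4f^4\Big)\,,
\end{equation}
with $\F_s(f)=\infty$ unless $f\in H^1\cap L^4$.

\begin{theorem}\label{thm:main}
There exist $\cA,\cB,\cC\in(0,\infty)$, depending only on $d$, such that the following holds for every $s\in\R$. Under the Ising model on $\Z_n^d$ with $\beta=\beta_c+sn^{-2}$ and $h=0$, the block field $\phi_n$ satisfies a large deviation principle in $L^2((\R/\Z)^d)$ with speed $n^{d-4}$ and rate function $\F_s-\min\F_s$.
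\end{theorem}

For $s>0$ the rate function has two wells and is not convex. We prove Theorem~\ref{thm:main} in a form that is uniform in the size of the torus (Theorem~\ref{thm:laplace}), and this allows us to pass to the infinite lattice. Let $m(\beta,h)$ be the magnetization on $\Z^d$ in a field $h>0$, and let $m^*(\beta)=m(\beta,0+)$.

\begin{theorem}\label{thm:state}
For $h>0$ let $m_0(\beta,h)$ be the positive root of $\cB(\beta_c-\beta)m+\cC m^3=h$. Then $m(\beta,h)/m_0(\beta,h)\to1$ as $(\beta,h)\to(\beta_c,0)$. Moreover, as $\beta\downarrow\beta_c$,
$$m^*(\beta)=\big(\sqrt{\cB/\cC}+o(1)\big)(\beta-\beta_c)^{1/2}\,.$$
\end{theorem}

The gradient term in \eqref{eq:GL} determines the cost of an interface. Given a unit vector $\nu$, take a box centered at $0$ with height $2\delta R$ in direction $\nu$ and a square cross-section of side $R$. Let $Z^+$ be its partition function with plus boundary condition. Let $Z^\pm$ be the one with boundary condition $+$ on $\{x\cdot\nu\geq0\}$ and $-$ elsewhere. The {\bf surface tension} is
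\begin{equation}\label{eq:deftau}
\tau_\beta(\nu)=\lim_{R\to\infty}R^{1-d}\log(Z^+/Z^\pm)\,.
\end{equation}
The limit exists, does not depend on $\delta>0$, and has a convex homogeneous extension \cite{MMR}. The {\bf Wulff crystal} $\{z:z\cdot\nu\leq\tau_\beta(\nu)\text{ for all }\nu\}$ is the shape of a large droplet of one phase inside the other, see \cite{Bod,CP}.

\begin{theorem}\label{thm:tension}
As $\beta\downarrow\beta_c$, uniformly over unit vectors $\nu$,
$$\tau_\beta(\nu)=(\tau_0+o(1))(\beta-\beta_c)^{3/2}\,,\qquad\tau_0=\frac{2\sqrt2}{3}\,\frac{\cA^{1/2}\cB^{3/2}}{\cC}\,.$$
Hence the Wulff crystal, scaled to have unit volume, converges to a Euclidean ball.
\end{theorem}

In a box with free boundary conditions the transition is expected to occur strictly above the critical point of $\Z^d$. This is predicted for percolation in \cite[Section 1.1]{BN}, and for the Ising model, with a shift of order $n^{-2}$, in \cite[Section 1.3]{LPS}. We find where order sets in. Let $\varphi_s$ be the nonnegative minimizer of $\F_s$ on $[0,1]^d$ with zero boundary values. It is classical that $\varphi_s$ is unique, and that it is nonzero precisely when $\cB s>d\pi^2\cA$.

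\begin{corollary}\label{cor:box}
Consider the Ising model on $\{1,\ldots,n\}^d$ with free boundary conditions, $h=0$ and $\beta=\beta_c+sn^{-2}$. Then the second moment of $n^{1-d}\sum_x\sigma_x$ converges to $(\int\varphi_s)^2$. This limit is positive if and only if $s>d\pi^2\cA/\cB$.
\end{corollary}

Lastly, the three constants are defined by sharp estimates in the subcritical phase on $\Z^d$. We write $G_\beta(x)=\av{\sigma_0\sigma_x}$ for the two-point function, $\hat G_\beta$ for its Fourier transform and $\chi=\hat G_\beta(0)$ for the susceptibility.

\begin{theorem}\label{thm:constants}
There exist $\cA,\cB,\cC\in(0,\infty)$ such that for all $T>0$ and $k\in\R^d$,
\begin{equation}\label{eq:twopoint}
\lim_{L\to\infty}L^{-2}\hat G_{\beta_c-TL^{-2}}(k/L)=\frac1{\cA\|k\|_2^2+\cB T}\,,
\end{equation}
and such that, as $\beta\uparrow\beta_c$ and $\chi^3h^2\to0$,
\begin{equation}\label{eq:cubic}
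m(\beta,h)=\chi h-(\cC+o(1))\chi^4h^3\,.
\end{equation}
\end{theorem}

\noindent The case $k=0$ of \eqref{eq:twopoint} is due to Panis \cite{Pan24}.

\subsection{Remarks}

\begin{remark}
There is no small parameter in these results. The interaction is nearest-neighbor, $d=5$ is allowed, and we use neither the lace expansion nor the renormalization group.
\end{remark}

\begin{remark}
The density of the infinite cluster in FK percolation with $q=2$ equals $m^*$, so Theorem~\ref{thm:state} gives its sharp asymptotics. Our proofs use the switching lemma and do not apply to Bernoulli percolation.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} and Corollary~\ref{cor:box} concern the window of width $n^{-2}$ in which the correlation length is comparable to $n$. They do not describe the fluctuations in the narrower window of width $V^{-1/2}$. We obtain no rates of convergence, and we do not treat $d=4$.
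\end{remark}

\subsection{Brief background}

Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} proved that critical scaling limits are Gaussian when $d\geq5$. The estimate $\chi\asymp(\beta_c-\beta)^{-1}$ is also in \cite{Aiz}. Aizenman and Fern\'andez \cite{AF} showed that $m(\beta_c,h)\asymp h^{1/3}$ and $m^*\asymp(\beta-\beta_c)^{1/2}$. Estimates involving distances are more recent. They include the two-point function \cite{DP}, the influence of a boundary \cite{EGPS}, the plateau on the torus \cite{LPS} and the near-critical mass \cite{Pan26}; see also \cite{DMPS}. These results identify orders of magnitude. The amplitude of $\chi$ was obtained in \cite{Pan24}. For percolation in high dimensions, amplitudes and scaling limits were obtained in \cite{BN,BH}.

Variational descriptions of the Ising model are classical in the Kac limit, where the range of the interaction tends to infinity \cite{LPe,ABCP}. For the weakly coupled $|\varphi|^4$ model the renormalization group gives precise results on the torus, see \cite{Park} and the references there. We are not aware of an earlier derivation of \eqref{eq:GL} for the nearest-neighbor Ising model in any dimension.

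For the surface tension in a coordinate direction, the inequalities of Bricmont, Lebowitz and Pfister \cite{BLP} and of Lebowitz and Pfister \cite{LPf}, combined with \cite{AF}, give $c(\beta-\beta_c)^2\leq\tau_\beta\leq C(\beta-\beta_c)$. The exponent $3/2$ is the prediction of van der Waals. In the plane, where the model is exactly solvable, the near-critical Wulff crystal is known to become round, see \cite{CM}.

\subsection{Notations and terminology}

\noindent{\bf Asymptotic notation.} The letters $c,C$ denote positive constants that may change from line to line and never depend on $L$ or $n$. Unless stated otherwise, $o(1)$ refers to $L\to\infty$. We write $|x|$ for the supremum norm and $\Gamma(x)=(1+|x|)^{2-d}$. Since $d\geq5$, we have $\Gamma*\Gamma(x)\leq C(1+|x|)^{4-d}$. We fix a smooth probability density $\rho$ on $[-1,1]^d$, even in each coordinate, and set $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$. The truncation of $f$ to the interval $[-M,M]$ is $[f]_M$.

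\medskip\noindent{\bf Ising notation.} A {\bf ferromagnet} $H$ is a finite graph with couplings $J_e\geq0$. Given a real field $h=(h_x)$, we write $Z_H(h)$, $\av{\cdot}_h$, $m_h(x)$ and $\Cov_h(x,y)$ for the partition function, expectation, magnetization and spin covariance. We write $G_H(x,y)=\av{\sigma_x\sigma_y}_0$. A boundary condition is a special case of a field. For a set $S$ of vertices or of edges, $H\setminus S$ is obtained by deleting $S$. We set $G_{H\setminus S}(x,y)=0$ if $x$ or $y$ was deleted.

\medskip\noindent{\bf Rescaling.} At scale $L$ we encode the couplings, the field and the magnetization by the piecewise constant functions
$$s_L(x/L)=\frac{L^2}d\sum_{i=1}^d(J_{x,x+e_i}-\beta_c)\,,\qquad\eta_L(x/L)=L^3h_x\,,\qquad u_L(x/L)=L\,m_h(x)\,.$$

\subsection{About the proof}

The main estimate of \cite{BN} says that the number of edges between two large clusters is proportional to the product of their sizes. As a result, raising $p$ acts as a mean-field interaction. We start from the same principle. For the Ising model it says that the excess energy of an edge is proportional to the square of the magnetization. We need it at every point, for every boundary condition and for fields of both signs.

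\begin{definition}
Let $K\geq3$. A ferromagnet $H$ is {\bf $K$-tame} at scale $L$ if it is a subgraph of $\Z^d$, or of $\Z_n^d$ with $n\geq L$, and $G_H(x,y)\leq K\Gamma(x-y)$ and $\sum_yG_H(x,y)\leq KL^2$ for all $x,y$. Given a field $h$, a vertex $x$ is {\bf $K$-regular} if $H$ contains $x+B_{L/K}$, and $|J_e-\beta_c|\leq KL^{-2}$ and $|h_y|\leq KL^{-3}$ in this box. Nothing is assumed about the field elsewhere.
\end{definition}

\begin{theorem}\label{thm:energy}
There is a constant $\cB$ such that for every $K$, uniformly over $K$-tame ferromagnets, fields $h$, $K$-regular vertices $x$ and neighbors $y$ of $x$,
$$\av{\sigma_x\sigma_y}_h-\av{\sigma_x\sigma_y}_0=\frac{\cB}{2d}\,m_h(x)^2+o(L^{-2})\,.$$
\end{theorem}

To prove this we encode a signed field by two ghost vertices, and show that the two arms of the resulting random current interact only near $x$. We identify the local law of a single arm by showing that a weighted count of its visits to many scales is concentrated. This device comes from the mixing theorem of Aizenman and Duminil-Copin \cite{ADC}, which Panis \cite{Pan24} used to construct the incipient infinite cluster.

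Theorem~\ref{thm:energy} says that the free energy solves a Hamilton--Jacobi equation in the couplings and the field. Along a characteristic the couplings are lowered and the field is changed to compensate, while the magnetization stays the same. A one-sided version of this motion, for constant positive fields, is familiar from \cite{AF}. By following a characteristic we move an arbitrary state deep into the subcritical phase, where Theorem~\ref{thm:constants} applies. This gives the Ginzburg--Landau equation, and also the compactness that we need.

\begin{theorem}\label{thm:pde}
Let $D\subset\R^d$ be an open cube. Consider $K$-tame ferromagnets with fields, at scales $L\to\infty$, in which all vertices of $LD$ are $K$-regular. Then $(u_L)$ is bounded on $D$ and relatively compact in $L^2_{\rm loc}(D)$. If $s_L\to s$ and $\eta_L\to\eta$ weakly, then every limit point $u$ is a weak solution in $D$ of
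\begin{equation}\label{eq:pde}
-\cA\Delta u-\cB su+\cC u^3=\eta\,.
\end{equation}
\end{theorem}

For $s<0$ the solution of \eqref{eq:pde} on the torus is unique, and Theorem~\ref{thm:main} follows by convex duality. To reach $s\geq0$ we condition on the spins outside a family of small boxes. Inside each box we apply Theorem~\ref{thm:energy}, and find that raising $\beta$ tilts the law of the block field by the exponential of its squared norm.

\subsection{Building blocks}\label{sec:blocks}

\subsubsection{Past results}

We use freely the inequalities of Griffiths, FKG, GHS and Lebowitz, Ginibre's inequality $|\av{\sigma_A}_g|\leq\av{\sigma_A}_h$ for $|g|\leq h$, and the Messager--Miracle-Sol\'e monotonicity of $G_\beta(x)$ in each $|x_i|$. On tori of even side we use the infrared bound and the chessboard estimate. See \cite{FV,ADC}. We also need the following results.

By \cite{Aiz,DP}, for $0<\delta\leq\beta_c$,
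\begin{equation}\label{eq:DP}
c\Gamma\leq G_{\beta_c}\leq C\Gamma\,,\qquad G_{\beta_c-\delta}(x)\leq C\Gamma(x)e^{-c\sqrt\delta|x|}\,,\qquad c/\delta\leq\chi(\beta_c-\delta)\leq C/\delta\,.
\end{equation}
By \cite[Theorem 1.1]{LPS}, for $\beta<\beta_c$ the two-point function of $\Z_n^d$ is at most $G_\beta(x)+C\chi/V$. In particular the torus at $\beta_c-TL^{-2}$ is tame whenever $T>0$ is fixed and $n\geq L$. By \cite{EGPS}, the magnetization at the center of $B_R$ with plus boundary condition satisfies
\begin{equation}\label{eq:onearm}
\av{\sigma_0}^+_{B_R,\beta_c}\leq C/R\,.
\end{equation}
So there is a unique Gibbs state at $\beta_c$ on $\Z^d$, and on each of its subgraphs. Ding, Song and Sun \cite{DSS} proved that in any ferromagnet, for any real field $g$ and any $h$ with values in $[0,\infty]$,
\begin{equation}\label{eq:DSS}
m_{g+h}-m_{g-h}\leq2m_h\,,\qquad\text{and hence}\qquad0\leq\Cov_g(x,y)\leq G_H(x,y)\,.
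\end{equation}
Finally, by the spectral representations in \cite[Section 5]{ADC}, for $\beta<\beta_c$ close to $\beta_c$ and for small $k$,
\begin{equation}\label{eq:RP}
t\mapsto t^2\hat G_\beta(te_1)\text{ increases on }[0,\pi]\,,\qquad\hat G_\beta(\|k\|_1e_1)\leq\hat G_\beta(k)+C\,.
\end{equation}

\subsubsection{Correlation estimates}

The first lemma is standard. The second says that a field of either sign changes the covariance very little as long as the magnetization $m_{|h|}$ is small.

\begin{lemma}\label{lem:delete}
For any ferromagnet $H$ and vertex set $S$,
\begin{equation}\label{eq:delete}
0\leq G_H(x,y)-G_{H\setminus S}(x,y)\leq\sum_{z\in S}G_H(x,z)G_H(z,y)\,.
\end{equation}
If $H'$ has couplings $J'\leq J$, then
\begin{equation}\label{eq:simon}
G_H(x,y)\leq G_{H'}(x,y)+\sum_{a,b}G_{H'}(x,a)(J_{ab}-J'_{ab})G_H(b,y)\,.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:sandwich}
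For any ferromagnet $H$, real field $h$ and subgraph $H'$ of $H$,
$$\Cov_h(x,y)\geq G_{H'}(x,y)-\sum_zG_{H'}(x,z)G_{H'}(z,y)\,m_{|h|}(z)^2\,.$$
\end{lemma}

\begin{lemma}\label{lem:boundary}
There are $c,C>0$ depending only on $d$ such that the following hold.
\begin{enumerate}
\item[(a)] If $J_e\leq\beta_c+cR^{-2}$ and $|h_x|\leq R^{-3}$ in $B_R$, then $G_{B_R}(x,y)\leq C\Gamma(x-y)$, and $|\av{\sigma_0}|\leq C/R$ for every boundary condition.
\item[(b)] For $0<\delta\leq\beta_c$ we have $\av{\sigma_0}^+_{B_R,\beta_c-\delta}\leq CR^{-1}e^{-c\sqrt\delta R}$.
\end{enumerate}
\end{lemma}

The last lemma lets us cut the graph along a surface that lies in a very subcritical region.

\begin{lemma}\label{lem:cut}
Fix $w,T>0$ with $w^2T\geq1$ and let $L$ be large. Let $\Sigma$ be a $(d-1)$-dimensional square, or the boundary of a cube, of side $R\geq wL$. Suppose that within distance $wL$ of $\Sigma$ the ferromagnet $H$ is the lattice with coupling $\beta_c-TL^{-2}$. Then we can lower the couplings in this region and obtain $H'$, in which the edges meeting $\Sigma$ have coupling $0$, so that for every field $h$ vanishing in this region,
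$$\Big|\log\frac{Z_H(h)}{Z_H(0)}-\log\frac{Z_{H'}(h)}{Z_{H'}(0)}\Big|\leq Cw^{-3}e^{-cw\sqrt T}\,L^{-3}R^{d-1}\,.$$
\end{lemma}

\subsection{Organization}

In Section~\ref{sec:main} we deduce Theorems~\ref{thm:main}--\ref{thm:tension} and Corollary~\ref{cor:box} from the results stated after them. In Section~\ref{sec:pde} we prove \eqref{eq:twopoint} and Theorem~\ref{thm:pde}, and check that the constants are positive. That section uses Theorem~\ref{thm:energy} and \eqref{eq:cubic}, which are proved in Section~\ref{sec:arms}. The lemmas of Section~\ref{sec:blocks} are proved in Section~\ref{sec:estimates}, using only past results and the identities of Section~\ref{sec:currents}.

\section{Proof of the main theorems given Theorems~\ref{thm:constants}, \ref{thm:energy} and~\ref{thm:pde}}\label{sec:main}

Let $n\geq L$ and set $\ell=n/L$ and $N=VL^{-4}=\ell^dL^{d-4}$. The block field $\phi=\phi_L$ is a function on $\T_\ell=(\R/\ell\Z)^d$. On $\T_\ell$ we use Lebesgue measure normalized to have mass one, in \eqref{eq:GL}, in the inner product $(\cdot,\cdot)$ and in the $L^2$ norm $\|\cdot\|$. We write $\|f\|_U=\|f\mathbf 1_U\|$, and we allow $s$ in \eqref{eq:GL} to be a function.

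\begin{theorem}\label{thm:laplace}
Fix $K$. Consider the Ising model on $\Z_n^d$ with no field and couplings $|J_e-\beta_c|\leq KL^{-2}$. Let $\Psi:L^2(\T_\ell)\to\R$ satisfy $|\Psi(f)-\Psi(g)|\leq K(1+\|f\|+\|g\|)\|f-g\|$. Then as $L\to\infty$, uniformly in $n\geq L$, in the couplings and in $\Psi$,
$$\frac1N\log\E e^{N\Psi(\phi)}=\sup(\Psi-\F_{s_L})+\min\F_{s_L}+o(1)\,.$$
\end{theorem}

Theorem~\ref{thm:main} follows by taking $L=n$. Indeed, $\F_s$ has compact level sets in $L^2$, so the Laplace principle for bounded Lipschitz functions implies the large deviation principle \cite[Section 1.2]{DE}.

\subsection{Proof of Theorem~\ref{thm:laplace}}

We may assume that $\Psi(0)=0$. All limits below are uniform as in the theorem.

\subsubsection{Conditioning outside small boxes}

Let $\delta>0$ be small. Divide $\Z_n$ into an even number of intervals with lengths in $[\delta L,2\delta L]$, and call their products {\bf cells}. The parities of the indices divide the cells into $2^d$ classes. Let $U$ be the union of one class, viewed also as a subset of $\T_\ell$. Enlarge each cell of $U$ by $\delta L/4$ on every side, and let $\mathscr G$ be generated by the spins outside the enlarged cells. Given $\mathscr G$, the enlarged cells are independent ferromagnets with boundary fields. By Lemma~\ref{lem:boundary}(a) they are tame, with susceptibility at most $\chi_\delta=C\delta^2L^2$. Set
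$$u(x/L)=L\,\E[\sigma_x\mid\mathscr G]\,,\qquad v=\E[\phi\mid\mathscr G]\,.$$

\begin{lemma}\label{lem:cells}
Uniformly in the conditioning, $|u|\leq C/\delta$ within distance $\delta/8$ of $U$, and
\begin{equation}\label{eq:equi}
\lim_{\eps\to0}\limsup_{L\to\infty}\sup_{|z|\leq\eps}\|u(\cdot+z)-u\|_U=0\,.
\end{equation}
In particular $\|u-v\|_U=o(1)$. Furthermore,
\begin{equation}\label{eq:conc}
\E\big[\exp(c\delta^{-2}N\|\phi-v\|^2)\mid\mathscr G\big]\leq e^{o(N)}\,.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $u$ is Lemma~\ref{lem:boundary}(a). The compactness in Theorem~\ref{thm:pde} holds along any sequence of cells and boundary conditions. This gives \eqref{eq:equi} on each cell, uniformly, and we average over the cells.

Let $X=\sigma-\E[\sigma\mid\mathscr G]$. By \eqref{eq:DSS} the covariance matrix has norm at most $\chi_\delta$ in every field. Hence $\E[e^{f\cdot X}\mid\mathscr G]\leq e^{\chi_\delta f\cdot f/2}$ for every vector $f$. Let $P$ be the operator of averaging over $B_r$, and let $g$ be a standard Gaussian vector. Take $f=Pg/\sqrt{2\chi_\delta}$ and integrate over $g$. We get
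$$\E\Big[\exp\Big(\frac{PX\cdot PX}{4\chi_\delta}\Big)\,\Big|\,\mathscr G\Big]\leq\det(1-P^2/2)^{-1/2}\leq e^{\operatorname{Tr}P^2}=e^{V/|B_r|}\,.$$
Since $PX\cdot PX=VL^{-2}\|\phi-v\|^2$ and $|B_r|\geq L^{9/2}$, this is \eqref{eq:conc}.
\end{proof}

Put $f^M=\rho_{1/M}*[f]_M$. The map $f\mapsto f^M$ is $1$-Lipschitz, so $\|\phi-\phi^M\|_U\leq2\|\phi-v\|+\|v-v^M\|_U$. Given $a>0$, we apply Lemma~\ref{lem:cells} with $\delta$ small in terms of $a$, and then H\"older's inequality over the $2^d$ classes. We obtain
\begin{equation}\label{eq:tight}
\limsup_{L\to\infty}\frac1N\log\E e^{aN\|\phi\|^2}<\infty\,,\qquad\lim_{M\to\infty}\limsup_{L\to\infty}\frac1N\log\E e^{aN\|\phi-\phi^M\|^2}=0\,.
\end{equation}

\subsubsection{The convex case}

Suppose that $J\equiv\beta_c-L^{-2}$. Write $\F=\F_{-1}$, and let $\F^*$ be its Legendre transform. For bounded $\eta$, let $u^\eta=\nabla\F^*(\eta)$ be the solution of \eqref{eq:pde} on $\T_\ell$. Let $\E_\eta$ be the measure tilted by $e^{N(\eta,\phi)}$, which amounts to adding a field of order $L^{-3}$. We claim that
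\begin{equation}\label{eq:convex}
\E_\eta\|\phi-u^\eta\|^2=o(1)\,,\qquad\frac1N\log\E e^{N(\eta,\phi)}=\F^*(\eta)+o(1)\,,
\end{equation}
uniformly over $\|\eta\|_\infty\leq K'$, for any fixed $K'$.

By \eqref{eq:DSS} the variance of $\phi(z)$ is at most $CL^2r^{2-d}=o(1)$. Suppose that along some sequence the rescaled magnetization and $u^\eta$ stay apart in $L^2$ of some unit cube. Center at this cube, lift to $\R^d$, and pass to a subsequence on which $\eta$ converges weakly. By Theorem~\ref{thm:pde} and elliptic regularity, both functions converge along a further subsequence to bounded solutions of the same equation \eqref{eq:pde} on $\R^d$, with $s=-1$. By the maximum principle the two solutions agree, a contradiction. This proves the first claim. The second follows by integrating the first along the segment from $0$ to $\eta$.

For the lower bound in the theorem, note that near maximizers $f$ of $\Psi-\F$ have $\F(f)\leq C$. Hence $\|f-f^M\|\leq C/M$, while $\F(f^M)\leq\F(f)$. So we may use $f^M$ in place of $f$, and $f^M=u^\eta$ for some $\eta$ bounded in terms of $M$. By Jensen's inequality and \eqref{eq:convex},
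$$\frac1N\log\E e^{N\Psi(\phi)}\geq\F^*(\eta)+\E_\eta[\Psi(\phi)-(\eta,\phi)]-o(1)=\Psi(f^M)-\F(f^M)-o(1)\,.$$

For the upper bound fix $\eps>0$. By \eqref{eq:tight} we may restrict to $\phi$ in the set $\mathcal K=\{f:\|f\|\leq C,\ \|f-f^{M}\|\leq\eps\}$, where $M=M(\eps)$. Let $K'$ be large. By Fenchel duality,
$$\F^{K'}(f):=\sup_{\|\eta\|_\infty\leq K'}\big[(\eta,f)-\F^*(\eta)\big]=\min_g\big[\F(g)+K'\|f-g\|_1\big]\,.$$
By \eqref{eq:tight} we may restrict further to $\|\phi-\phi^{M'}\|\leq\eps/K'$ for some large $M'$. The functions $\phi^{M'}$ are uniformly bounded and Lipschitz. So the remaining event is covered by $e^{O(\ell^d)}=e^{o(N)}$ balls of radius $4\eps/K'$ with centers in $\mathcal K$. On each ball we use Markov's inequality with \eqref{eq:convex}, and get
$$\frac1N\log\E e^{N\Psi(\phi)}\leq\sup_{\mathcal K}(\Psi-\F^{K'})+C\eps+o(1)\,.$$
In the supremum only functions with $\F^{K'}(f)\leq C$ matter. For such $f$ the minimizer $g$ has $\|g\|_4\leq C$, and $|f-g|\leq K'^{-1/2}$ outside a set of measure $CK'^{-1/2}$. Since $f$ is within $\eps$ of a function bounded by $M$, we get $\|f-g\|\leq2\eps$ when $K'$ is large. Hence $\Psi(f)-\F^{K'}(f)\leq\Psi(g)-\F(g)+C\eps$, which completes this case.

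\subsubsection{Changing the couplings}

We pass from $\beta_c-L^{-2}$ to the given couplings in $2^d$ steps. In each step we change the edges $\{x,x+e_i\}$ with $x$ in one class $U$. Let $J^t$, $t\in[0,1]$, be the linear interpolation in one step, with the corresponding $\E_t$, $s^t$, $u^t$ and $v^t$. Let
$$\mathcal Q(f)=\frac{\cB}2\int(s^1-s^0)f^2\,.$$
We show that
\begin{equation}\label{eq:step}
\frac1N\log\E_1e^{N\Psi(\phi)}-\frac1N\log\E_0e^{N(\Psi+\mathcal Q)(\phi)}
\end{equation}
does not depend on $\Psi$, up to an error that vanishes as $L\to\infty$ and then $\delta\to0$. The $2^d$ forms $\mathcal Q$ add up to $\F_{-1}-\F_{s_L}$. So the theorem then follows from the convex case, the additive constant being fixed by $\Psi=0$.

First we bound $x=\|u^t-u^0\|$. Let $\mathcal H$ be the relative entropy of the conditional law at time $t$ with respect to the one at time $0$. The sub-Gaussian bound in the proof of Lemma~\ref{lem:cells} gives $x^2\leq C\delta^2\mathcal H/N$. The sum of the relative entropies in the two directions is explicit, and so
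$$\mathcal H\leq\sum_{e=ab}(J^t_e-J^0_e)\big(\E_t[\sigma_a\sigma_b\mid\mathscr G]-\E_0[\sigma_a\sigma_b\mid\mathscr G]\big)\leq CN(1+x/\delta)\,.$$
Here we used Theorem~\ref{thm:energy} in each enlarged cell, and $|u^t|\leq C/\delta$. The zero-field terms in that theorem change by $O(L^{-2})$, by Lebowitz's inequality and $\sum\Gamma^2<\infty$. It follows that $x\leq C\delta$.

Next, the density of $\E_1$ with respect to $\E_0$ on $\mathscr G$ is proportional to a product over the enlarged cells of ratios of partition functions. By Theorem~\ref{thm:energy}, its logarithm divided by $N$ is a constant plus
$$\int_0^1\mathcal Q(u^t)\,dt+o(1)=\mathcal Q(v^0)+O\big(\delta(1+\|v^0\|)\big)\,.$$
We now transform the first term of \eqref{eq:step}. We replace $\Psi(\phi)$ by $\Psi(v^1)$, change the measure to $\E_0$, replace $v^1$ by $v^0$, and replace $(\Psi+\mathcal Q)(v^0)$ by $(\Psi+\mathcal Q)(\phi)$. Each replacement, made under $\E_t$ with $t\in\{0,1\}$, changes the exponent by at most $NY$, where
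$$Y=C\delta(1+\|\phi\|^2)+C\delta^{-1}\|\phi-v^t\|^2\,.$$
By \eqref{eq:conc} and \eqref{eq:tight}, $N^{-1}\log\E_te^{aNY}$ vanishes as $L\to\infty$ and $\delta\to0$, for every $a$. By H\"older's inequality and the first bound in \eqref{eq:tight}, the replacements therefore have a vanishing effect. \qed

\subsection{Proof of Theorem~\ref{thm:state}}

Let $\beta=\beta_c+sL^{-2}$. Apply Theorem~\ref{thm:laplace} with $\Psi(f)=\eta\int f$ and let $n\to\infty$ first. The pressure $p$ on $\Z^d$ satisfies
$$L^4\big(p(\beta,\eta L^{-3})-p(\beta,0)\big)\longrightarrow P(s,\eta)-P(s,0)\,,\qquad P(s,\eta)=\max_x\Big(\eta x+\frac{\cB s}2x^2-\frac{\cC}4x^4\Big)\,,$$
locally uniformly. By convexity the derivatives in $\eta$ converge locally uniformly on $\{\eta>0\}$. That is, $Lm(\beta,\eta L^{-3})$ converges to the positive root of $\cC x^3-\cB sx=\eta$.

Let $s=1$ and $\phi_*=\sqrt{\cB/\cC}$. Letting $\eta\downarrow0$ gives $\limsup Lm^*\leq\phi_*$. For the converse take $n$ even. For small $c$, the function $\Psi(f)=c\||f|-\phi_*\|^2$ is at most $\F_1-\min\F_1$. So Theorem~\ref{thm:laplace} and Jensen's inequality give $\E\Psi(\phi)=o(1)$. With $\bar\phi=\int\phi$, the infrared bound gives $\E\|\phi-\bar\phi\|^2\leq CL^2r^{2-d}=o(1)$. By translation invariance, uniformly in $z$ and in even $n\geq L$,
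\begin{equation}\label{eq:order}
\E\big(\phi(z)-\phi_*\operatorname{sgn}\bar\phi\big)^2=o(1)\,.
\end{equation}
Jensen's inequality also gives $p(\beta,h)-p(\beta,0)\geq hL^{-1}\limsup_n\E|\bar\phi|$. Hence $Lm^*\to\phi_*$.

Now take any sequence $(\beta,h)\to(\beta_c,0)$ and set $L^{-2}=\max(|\beta-\beta_c|,h^{2/3})$. We may assume that $(s,\eta)$ converges. We have treated the limits with $\eta>0$. The limit $(1,0)$ follows from monotonicity in $h$, and the limit $(-1,0)$ follows from Theorem~\ref{thm:constants}. \qed

\subsection{Proof of Corollary~\ref{cor:box}}

Take $L=n$ and the torus of side $3n$. Let the couplings be $\beta_c+sn^{-2}$ in the box and $\beta_c-Tn^{-2}$ elsewhere. As $T\to\infty$, any sequence of near minimizers of the corresponding functionals approaches $\{\pm\varphi_s\}$ in $L^2$, by compactness. So by Theorem~\ref{thm:laplace}, for each $\eps>0$ there is $c>0$ such that for all large $T$, the field $\phi$ is within $\eps$ of $\{\pm\varphi_s\}$ with probability at least $1-e^{-cN}$ when $n$ is large. Correlations are nonnegative, so the second moment in the corollary lies between those of the integrals of $\phi$ over slightly smaller and slightly larger cubes. Together with \eqref{eq:tight} and Griffiths' inequality this gives the upper bound.

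For the lower bound, let $\Sigma$ be the boundary of the concentric cube of side $(1+4w)n$. Apply Lemma~\ref{lem:cut} to the complement of the box, with the spins of the box acting as a field. The cut changes the law of these spins by a factor $e^{\pm\eps_TN}$, where $\eps_T\to0$ as $T\to\infty$. So inside the box $\phi$ still concentrates near $\{\pm\varphi_s\}$. After the cut, correlations in the box are dominated by those of the free box bounded by $\Sigma$ with coupling $\beta_c+sn^{-2}$. We conclude by letting $T\to\infty$ and then $w\to0$, since $\int\varphi_s$ is continuous in $s$. \qed

\subsection{Proof of Theorem~\ref{thm:tension}}

By Ginibre's inequality $\tau_\beta(\nu)$ increases in $\beta$, so we may take $\beta=\beta_c+L^{-2}$ with $L$ an integer. By convexity we may fix $\nu$. In this proof integrals are with respect to ordinary Lebesgue measure. Let
$$W(x)=\frac{\cC}4(x^2-\phi_*^2)^2\,,\qquad\En_D(f)=\int_D\Big(\frac{\cA}2|\nabla f|^2+W(f)\Big)\,.$$
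Then $\tau_0=\int_{-\phi_*}^{\phi_*}\sqrt{2\cA W}$ is the least energy of a function on $\R$ that goes from $-\phi_*$ to $\phi_*$.

\subsubsection{The upper bound}

Fix $w>0$. In the box of \eqref{eq:deftau}, lower the couplings in the slab $\{|x\cdot\nu|\leq 2wL\}$ by $tL^{-2}$, where $t\in[0,T+1]$. Let $F(t)=\log(Z^+/Z^\pm)$. We apply Lemma~\ref{lem:cut} to the middle cross-section, leaving out a margin of width $L^2$. Once all edges crossing the middle plane are removed, $Z^+=Z^\pm$. Hence
\begin{equation}\label{eq:FT}
F(T+1)\leq Cw^{-3}e^{-cw\sqrt T}L^{-3}R^{d-1}+O_L(R^{d-2})\,.
\end{equation}

To bound $F(0)-F(T+1)$, let $e(t)$ be the minimum of $\En_\R(f)+\frac{\cB t}2\int_{-2w}^{2w}f^2$ over $f\in\phi_*+H^1(\R)$. Let $f_t$ be a nonnegative minimizer; it is bounded away from $0$. The function $e$ is concave, $e(0)=0$, and $e'(t)=\frac{\cB}2\int_{-2w}^{2w}f_t^2$ for almost every $t$. Testing with functions that vanish on $[-2w,2w]$ gives $e(t)\leq\tau_0+4wW(0)$.

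The function $f(z)=f_t(z\cdot\nu)$ solves \eqref{eq:pde} with $s=1-t\mathbf 1_{|z\cdot\nu|\leq2w}$ and $\eta=0$. Every bounded solution $u$ of this equation on $\R^d$ satisfies $|u|\leq f$. Indeed, $q=u/f$ solves $\cA\operatorname{div}(f^2\nabla q)=\cC f^4(q^3-q)$, so $|q|\leq1$ by the maximum principle.

Consider a cell of side $\delta' L$ that meets the slab, with $\delta'$ small, at distance at least $L^2$ from the boundary of the box. Condition on the spins outside the enlarged cell, and let $u$ be the rescaled conditional magnetization. On the cell $u$ is bounded, and $\phi-u\to0$ in mean square by \eqref{eq:DSS} and \eqref{eq:equi}. The same holds for all cells nearby. So by Theorem~\ref{thm:pde} the law of $\phi$, centered at a nearby point of the middle plane, is tight in $L^2_{\rm loc}(\R^d)$. Its limit points are supported on bounded solutions, hence on functions with $|u|\leq f$.

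Now apply Theorem~\ref{thm:energy} in the enlarged cell, under both boundary conditions. The zero-field term is the same for both. So for an edge $xy$ of the cell,
$$\av{\sigma_x\sigma_y}^+-\av{\sigma_x\sigma_y}^\pm\leq\frac{\cB}{2d}L^{-2}\av{u(x/L)^2}^++o(L^{-2})\,.$$
Summing over the slab gives, uniformly in $t$,
$$-F'(t)\leq\Big(\frac{\cB}2\int_{-2w}^{2w}f_t^2+o(1)\Big)L^{-3}R^{d-1}+O_L(R^{d-2})\,.$$
We integrate over $t$ and add \eqref{eq:FT}. Letting $R\to\infty$, $L\to\infty$, $T\to\infty$ and $w\to0$, in this order, gives $\limsup L^3\tau_\beta(\nu)\leq\tau_0$.

\subsubsection{The lower bound}

We work on a torus whose side $n$ is a multiple of $2L$, and set $\lambda=L^{d-4}$. We fix a small $\eps$, then take $L$ large in terms of $\eps$, then $\delta$ small, and then let $n\to\infty$. The constants $C$ do not depend on these parameters. The division of $\Z_n^d$ into boxes of side $L$ divides $\T_\ell$ into closed unit cubes. For a unit cube $Q$, let $Q^-$ be the set of its points at distance at least $2\eps$ from $\partial Q$.

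\begin{claim}\label{clm:chess}
Let $\mathfrak e(z)\geq0$ be a function of the restriction of $\phi$ to $z+[-\eps,\eps]^d$, covariant under translations and coordinate reflections. Suppose that $\int_{Q^-}\mathfrak e$ is a Lipschitz function on $L^2(Q)$ and is at most $\En_Q+\theta$. Then for every union $S$ of cubes of the division,
$$\E\exp\Big((1-5d\eps)\lambda\int_S\mathfrak e\Big)\leq\exp\big(2^d(\theta+o(1))\lambda|S|\big)\,.$$
\end{claim}

\begin{proof}
By Theorem~\ref{thm:laplace}, $\E\exp(\lambda\sum_Q\int_{Q^-}\mathfrak e)\leq e^{(\theta+o(1))\lambda\ell^d}$, where the sum is over all cubes. By the chessboard estimate, the sum over any $k$ cubes gives at most $e^{(\theta+o(1))\lambda k}$. The same holds for each of the $L^d$ translates of the division. In each translate at most $2^d|S|$ cubes overlap $S$, and every point lies in some $Q^-$ for a fraction at least $1-5d\eps$ of the translates. Jensen's inequality concludes the proof.
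\end{proof}

Let $\tilde\phi=\rho_\eps*[\phi]_{\phi_*}$. Since $\sqrt W$ is Lipschitz on $[-\phi_*,\phi_*]$, every function $\phi$ satisfies
$$\En_{Q^-}(\tilde\phi)\leq(1+C\eps)\En_Q(\phi)\,,\qquad\eps\int_{Q^-}|\phi-\tilde\phi|\leq C\eps\sqrt{\En_Q(\phi)}\leq\En_Q(\phi)+C\eps^2\,.$$
Call a cube {\bf bad} if $|\tilde\phi|<\phi_*-\eps$ at one of its points. Since $\tilde\phi$ is $C/\eps$-Lipschitz, a bad cube has $\En_Q(\tilde\phi)\geq c(\eps)$. So Claim~\ref{clm:chess} gives, for some $c_\eps>0$,
\begin{equation}\label{eq:peierls}
\E\big[e^{(1-C\eps)\lambda\En_S(\tilde\phi)};\text{ all cubes of $S$ are bad}\big]\leq e^{-c_\eps\lambda|S|}\,.
\end{equation}
Call a component of the union of the bad cubes {\bf large} if it has at least $\log^2\ell$ cubes, and {\bf small} otherwise. Let $\mathcal S$ be the union of the large components. There are at most $C^k$ connected sets of $k$ cubes containing a given cube. Summing \eqref{eq:peierls} over the values of $\mathcal S$ thus gives $\E e^{(1-C\eps)\lambda\En_{\mathcal S}(\tilde\phi)}\leq2$.

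We now use the Modica--Mortola bound $\sqrt{2\cA W(f)}\,|\nabla f|\leq\frac{\cA}2|\nabla f|^2+W(f)$, see \cite{Mod}. Choose an odd function $\Phi$ with $\Phi=\phi_*$ on $[\phi_*-\eps,\infty)$ and $0\leq\Phi'\leq(1+C\eps)\frac{2\phi_*}{\tau_0}\sqrt{2\cA W}$. The outer boundary of a small component is connected, and $|\tilde\phi|\geq\phi_*-\eps$ on it. So $\Phi(\tilde\phi)$ is constant there. Let $\hat\phi$ be obtained from $\Phi(\tilde\phi)$ by using this constant on each outermost small component and in its holes. Then $\nabla\hat\phi$ is supported in $\mathcal S$, and
\begin{equation}\label{eq:BV}
\E\exp\Big(\gamma\lambda\int|\nabla\hat\phi|\Big)\leq2\,,\qquad\gamma=(1-C\eps)\frac{\tau_0}{2\phi_*}\,.
\end{equation}

Let $R=n/(4d)$. Let $\Pi\subset\T_\ell$ be a box whose cross-section orthogonal to $\nu$ is a square of side $R/L$, and which consists of five layers of thickness $3\delta R/L$. We claim that
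\begin{equation}\label{eq:close}
\int_\Pi|\phi-\hat\phi|\leq C\eps|\Pi|\qquad\text{with probability at least }1-e^{-\ell^{d-1/2}}\,.
\end{equation}
Claim~\ref{clm:chess} with $\mathfrak e=\eps|\phi-\tilde\phi|$ gives such a bound for $\phi-\tilde\phi$. Also $|\tilde\phi-\hat\phi|\leq\eps$ outside the bad cubes and the holes of small components. By \eqref{eq:peierls}, more than $\eps|\Pi|$ bad cubes meet $\Pi$ with probability at most $e^{-|\Pi|}$. A small component of $k$ cubes encloses volume at most $k^d$. By \eqref{eq:peierls}, the probability that there are $j=\lceil\eps k^{-d-2}|\Pi|\rceil$ such components within distance $k$ of $\Pi$ is at most $\binom{\lceil C|\Pi|\rceil}{j}(Ce^{-c_\eps\lambda})^{kj}\leq e^{-j}$. Summing over $k<\log^2\ell$ proves \eqref{eq:close}.

Let $\xi$ vanish outside $\Pi$ and be a piecewise linear function of $z\cdot\nu$ inside it, with the values $0,-1,-1,1,1,0$ on the successive faces of the layers. Let $\eta=\gamma\,\partial_\nu\xi$, and define a field $h$ by $\sum h_x\sigma_x=\lambda\int\eta\phi$. Then $\int\eta\hat\phi\leq\gamma\int|\nabla\hat\phi|$ and $\sum|h_x|=O_L(\ell^{d-1})$. So \eqref{eq:BV} and \eqref{eq:close} give
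$$\log\frac{Z(h)}{Z(0)}\leq C\eps L^{-3}R^{d-1}\,.$$
On the other hand, $\sum|h_x|\sigma_x=\lambda\int|\eta|\phi$ and $\lambda\int|\eta|=4\gamma L^{-3}R^{d-1}$. By \eqref{eq:order}, we have $\int|\eta|\phi\geq(\phi_*-\eps)\int|\eta|$ with probability at least $1/3$. Therefore
\begin{equation}\label{eq:ratio}
\log\frac{Z(|h|)}{Z(h)}\geq(2\tau_0-C\eps)L^{-3}R^{d-1}\,.
\end{equation}

It remains to compare the left hand side with $\tau_\beta(\nu)$. Add two vertices $\ga$ and $\gb$, joined to each $x$ with couplings $h_x^+$ and $h_x^-$. The left hand side of \eqref{eq:ratio} equals $2\operatorname{artanh}\av{\sigma_\ga\sigma_\gb}$, so it increases with all couplings. In the middle of the second and fourth layers, where $h=0$, place a translate of the box of \eqref{eq:deftau}. Join to $\ga$, with infinite coupling, all vertices outside these two boxes that lie between their middle planes and within distance $C$ of $L\Pi$. Join all other vertices outside the two boxes to $\gb$ in the same way. This creates at most $C\delta R^{d-1}$ edges between $\ga$ and $\gb$. Hence the left hand side of \eqref{eq:ratio} is at most $(2\tau_\beta(\nu)+C\delta)R^{d-1}$ for large $R$. Letting $\delta\to0$ gives $L^3\tau_\beta(\nu)\geq\tau_0-C\eps$. \qed

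\section{The Ginzburg--Landau equation}\label{sec:pde}

In this section we assume Theorem~\ref{thm:energy} and \eqref{eq:cubic}, with constants $\cB,\cC\geq0$.

Fix $T>0$ and consider $\Z^d$ at $\beta=\beta_c-TL^{-2}$. Let $\G_T^L(x/L)=L^{d-2}G_\beta(x)$. In a bounded field $h=L^{-3}\eta$ the Gibbs state is unique, by \eqref{eq:DSS} and Lemma~\ref{lem:boundary}(b). We write its rescaled magnetization as
$$\G_T^L*\eta-\mathcal R(\eta)\,,$$
where $*$ is convolution on $L^{-1}\Z^d$ with weight $L^{-d}$. The derivative of $\mathcal R$ is given by the kernel $G_\beta-\Cov_h$, and $m_{|h|}\leq\chi\|h\|_\infty$. So \eqref{eq:DSS} and Lemma~\ref{lem:sandwich} show that if $|\eta|,|\eta'|\leq MT$, then
\begin{equation}\label{eq:remainder}
|\mathcal R(\eta)-\mathcal R(\eta')|\leq CM^2\,\G_T^L*\G_T^L*|\eta-\eta'|\,,\qquad|\mathcal R(\eta)|\leq CM^3/T\,.
\end{equation}

\subsection{The two-point function: proof of \eqref{eq:twopoint}}

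Let $g_T^L(k)=L^{-2}\hat G_\beta(k/L)$. By \eqref{eq:DP}, this function is analytic and bounded by $C/T$ on $\{|\operatorname{Im}k|\leq c\sqrt T\}$, and $g_T^L(0)\geq c/T$. By Lebowitz's inequality it is locally Lipschitz in $T$, uniformly in $L$. Let $g_T$ be a limit along a subsequence, simultaneously for all $T$. By Cauchy's estimate,
\begin{equation}\label{eq:ball}
|1/g_T(k)|\leq CT\qquad\text{for complex $k$ with }|k|\leq c\sqrt T\,.
\end{equation}

Take a real $k$ and the field $\eta(z)=t\cos(k\cdot z)$ on a box $\Lambda$ with free boundary conditions. Let $\Lambda\uparrow\Z^d$ at fixed $L$, and let $a$ be the mean of $\cos^2(k\cdot z)$. By \eqref{eq:remainder}, the rescaled magnetization in the bulk is $g_T^L(k)\eta+O(t^3)$. So $L^4|\Lambda|^{-1}\log(Z(h)/Z(0))$ equals $\frac12at^2g_T^L(k)+O(t^4)$ in the limit. By Theorem~\ref{thm:energy}, its derivative in $T$ is $-\frac{\cB}2at^2g_T^L(k)^2+O(t^4)+o(1)$. We integrate over $T$, let $L\to\infty$ and then let $t\to0$. This gives
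$$\partial_Tg_T=-\cB g_T^2\,.$$

Hence $1/g_T(k)-\cB T$ does not depend on $T$. By \eqref{eq:ball} it extends to an entire function of at most quadratic growth, so it is a polynomial of degree at most two. It vanishes at $0$, as we see by letting $T\to0$. By the symmetries of $\Z^d$ it equals $\cA\|k\|_2^2$. We have $\cB>0$ since $g_T(0)$ is finite. We have $\cA>0$ since $g_T$ is the Fourier transform of a nonzero positive measure with a density.

It remains to show that $\cA$ does not depend on the subsequence. Let $\cA$ and $\cA'$ be the values along sequences $L$ and $L'$. We may assume that $L'/L\to\infty$. Let $\beta=\beta_c-L'^{-2}$. By \eqref{eq:RP}, for any fixed $t>0$ and all $k$ with $\|k\|_1\leq1$,
$$\frac{t^2}{\cA't^2+\cB}\leq L^{-2}\hat G_\beta(e_1/L)+o(1)\leq L^{-2}\hat G_\beta(k/L)+o(1)\,.$$
Integrate against a smooth probability density $\theta$ supported in $\{\|k\|_1<1\}$, close to $e_1$. By \eqref{eq:simon} we have $0\leq G_\beta-G_{\beta_c-TL^{-2}}\leq CTL^{-2}\,\Gamma*\Gamma$. Since the Fourier transform of $\theta$ decays rapidly, the integral of the right hand side is $\int\theta g_T^L+O(T)+o(1)$. We let $L\to\infty$, $T\to0$ and $t\to\infty$, and then concentrate $\theta$ at $e_1$. We get $1/\cA'\leq1/\cA$, and by symmetry $\cA=\cA'$. \qed

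\medskip

The functions $\G_T^L$ are monotone in each $|z_i|$ and obey \eqref{eq:DP}, so they are relatively compact in $L^1(\R^d)$. Hence they converge in $L^1$ to the kernel $\G_T$ of $(\cB T-\cA\Delta)^{-1}$.

\subsection{Proof of Theorem~\ref{thm:pde}}

The bound on $u=u_L$ is Lemma~\ref{lem:boundary}(a). Fix $T>K$. We change the couplings of the edges $\{x,x+e_i\}$ with $x\in LD$ linearly in $t\in[0,1]$, from $J$ to $\beta_c-TL^{-2}$. At the same time we change the field on $D$ to
$$\eta^t=\eta_L+t\cB(s_L+T)u\,.$$
These ferromagnets are tame and the vertices of $LD$ are regular, with a constant that depends on $T$. Let $u^t$ be the rescaled magnetization. In this proof norms and inner products are those of $L^2(D)$.

\begin{lemma}\label{lem:char}
For fixed $T$ we have $\|u^1-u\|=o(1)$.
\end{lemma}

\begin{proof}
Let $f$ be an additional field on $D$ with $|f|\leq1$. Let $u^{t,f}$ be the resulting magnetization, and let $P_t(f)=L^{4-d}\log(Z(h)/Z(0))$, where the couplings and the total field $h$ are those at time $t$. By Theorem~\ref{thm:energy},
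$$\partial_tP_t(f)=\cB\int_D(s_L+T)\Big(u\,u^{t,f}-\frac12(u^{t,f})^2\Big)+o(1)=\frac{\cB}2\int_D(s_L+T)\big(u^2-(u^{t,f}-u)^2\big)+o(1)\,.$$
By \eqref{eq:DSS} we have $\|u^{t,f}-u^t\|\leq C\|f\|$ and $|P_t(f)-P_t(0)-(f,u^t)|\leq C\|f\|^2$. Subtract the last display for $f=0$ and integrate over time. We obtain, uniformly in $f$,
$$(f,u^t-u)\leq C_T\|f\|\int_0^t\|u^{t'}-u\|\,dt'+C_T\|f\|^2+o(1)\,.$$
Take $f=c(u^t-u)$ with $c=c(T)$ small, and apply Gronwall's inequality.
\end{proof}

At time $1$ the couplings in $LD$ are $\beta_c-TL^{-2}$. Extend $\eta^1$ by $0$ outside $D$, and let $D'$ be a compact subset of $D$. By \eqref{eq:DSS} and Lemma~\ref{lem:boundary}(b), the spins outside $LD$ have little influence on $LD'$. More precisely,
\begin{equation}\label{eq:rep}
u^1=\G_T^L*\eta^1-\mathcal R(\eta^1)+O(e^{-c\sqrt T})\qquad\text{on }D'\,.
\end{equation}
Here $|\eta^1|\leq CT$ with $C$ independent of $T$, so $|\mathcal R(\eta^1)|\leq C/T$. The first term of \eqref{eq:rep} ranges in a relatively compact subset of $L^2(D')$. By Lemma~\ref{lem:char}, for every large $T$ the sequence $u_L$ is eventually within $C/T$ of a compact set. So it is relatively compact.

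Suppose now that $u_L\to u_\infty$. To evaluate $\mathcal R(\eta^1)$ at a point $z$, we compare $\eta^1$ with the constant field $\cB Tu_L(z)$. By \eqref{eq:twopoint} and \eqref{eq:cubic}, the value of $\cB T\mathcal R$ for this constant field is $\cC u_L(z)^3$, up to an error that vanishes as $L\to\infty$ and then $T\to\infty$. By \eqref{eq:remainder}, the two values of $T\mathcal R$ differ by at most
$$CT^2\,\G_T^L*\G_T^L*|u_L\mathbf 1_D-u_L(z)|\,(z)+C/T\,.$$
The kernel $T^2\G_T*\G_T$ has bounded mass and concentrates at $0$. So the last display vanishes in $L^1(D')$ in the same limit, and $\cB T\mathcal R(\eta^1)\to\cC u_\infty^3$.

Let $\psi$ be smooth and supported in $D'$. We integrate \eqref{eq:rep} against $(\cB T-\cA\Delta)\psi$ and let $L\to\infty$. This gives
$$\int u_\infty(\cB T-\cA\Delta)\psi=\int\big(\eta+\cB(s+T)u_\infty\big)\psi-\cC\int u_\infty^3\psi+\eps_T\,,$$
where $\eps_T\to0$ as $T\to\infty$. The terms proportional to $T$ cancel, and \eqref{eq:pde} follows. \qed

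\medskip

Finally we check that $\cC>0$. Apply Theorem~\ref{thm:pde} on the torus with $s=-T$ and $\eta=1$. The limit is a constant $u$ with $\cB Tu+\cC u^3=1$. By Lemma~\ref{lem:boundary}(a), $u$ is bounded uniformly in $T>0$. Letting $T\to0$ shows that $\cC>0$.

\section{One arm and two arms}\label{sec:arms}

In this section we prove Theorem~\ref{thm:energy} and \eqref{eq:cubic}. The letter $r$ now denotes a fixed radius, unrelated to \eqref{eq:block}.

\subsection{Random currents}\label{sec:currents}

A current on $H$ is a function $\cur$ from the edges to $\{0,1,2,\ldots\}$. Its weight is $w(\cur)=\prod J_e^{\cur_e}/\cur_e!$, and its sources $\partial\cur$ are the vertices of odd degree. Let $\W_H^{A,B}$ be the measure on pairs of currents with sources $A$ and $B$ that gives a pair the mass $w(\cur_1)w(\cur_2)/(\sum_{\partial\cur=\emptyset}w(\cur))^2$. Its total mass is $\av{\sigma_A}\av{\sigma_B}$. We write $\W^A=\W^{A,\emptyset}$ and $\PP=\W^{\emptyset}$. Connections and the clusters $\C(x)$ refer to the support of $\cur_1+\cur_2$.

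The switching lemma \cite{Aiz} gives, for any function $F$ of $\cur_1+\cur_2$,
\begin{equation}\label{eq:switch}
\W^{xy}[F;z\in\C(x)]=\W^{xz,zy}[F]\,.
\end{equation}
By \cite[Proposition A.3]{ADC}, writing $G=G_H$,
\begin{equation}\label{eq:second}
\W^{xy}[u,v\in\C(x)]\leq G(x,u)G(u,v)G(v,y)+G(x,v)G(v,u)G(u,y)\,.
\end{equation}
If we condition on a union $\C$ of clusters, then the remaining currents are a pair of currents on $H\setminus\C$ with the remaining sources. In particular, placing two more sources $x,y$ outside $\C$ multiplies the mass by $G_{H\setminus\C}(x,y)$.

A field $h\geq0$ is encoded by a ghost vertex $\gh$, joined to each $x$ with coupling $h_x$. Then $m_h(x)=G(x,\gh)$, and
\begin{equation}\label{eq:ghost}
\Cov_h(x,y)=\W^{xy}[x\nlr\gh]=\PP[G_{H\setminus\C(\gh)}(x,y)]\,,\qquad\PP[z\in\C(\gh)]=m_h(z)^2\,.
\end{equation}

To compare a signed field $g$ with a field $|h|\geq|g|$ we add two ghosts $\ga$ and $\gb$, with couplings $(|h_x|+g_x)/2$ and $(|h_x|-g_x)/2$. Given $\sigma_\ga=1$, the field is $|h|$ if $\sigma_\gb=1$ and is $g$ if $\sigma_\gb=-1$. Let $\pi=1-G(\ga,\gb)^2=\PP[\ga\nlr\gb]$. For a function $f$ of $\C(\ga)$, set
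\begin{equation}\label{eq:V}
\Vm^x_\ga[f]=\pi^{-1}\W^{x\ga}[f;\ga\nlr\gb]=\PP\big[\W^{x\ga}_{H\setminus\C(\gb)}[f]\ \big|\ \ga\nlr\gb\big]\,,
\end{equation}
and define $\Vm^x_\gb$ symmetrically. Exploring the two clusters in either order gives
\begin{equation}\label{eq:twoorders}
\Vm^x_\ga\big[f\,G_{H\setminus\C(\ga)}(y,\gb)\big]=\Vm^y_\gb\big[\W^{x\ga}_{H\setminus\C(\gb)}[f]\big]\,.
\end{equation}
Let $t(x,y)$ be this quantity for $f=1$. By switching, the covariance of $\sigma_x\sigma_y$ and $\sigma_\ga\sigma_\gb$ is $\W^{xy\ga\gb}[\ga\nlr\gb]=\pi(t(x,y)+t(y,x))$. Similarly $\pi\Vm_\ga^x[1]=G(x,\ga)-G(x,\gb)G(\ga,\gb)$. Conditioning on $\sigma_\ga\sigma_\gb$ turns these identities into
\begin{equation}\label{eq:twoghost}
\av{\sigma_x\sigma_y}_{|h|}-\av{\sigma_x\sigma_y}_g=2t(x,y)+2t(y,x)\,,\qquad m_g(x)=\Vm^x_\ga[1]-\Vm^x_\gb[1]\,.
\end{equation}
By Griffiths' inequality $0\leq t(x,y)\leq m_{|h|}(x)m_{|h|}(y)$. Taking $g=h$ and $g=0$ we obtain
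\begin{equation}\label{eq:crude}
|\av{\sigma_x\sigma_y}_h-\av{\sigma_x\sigma_y}_0|\leq4m_{|h|}(x)m_{|h|}(y)\,.
\end{equation}

\subsection{The local law of one arm}

\begin{definition}
A {\bf reference sequence} consists of numbers $b_j\to0$ and ferromagnets $H_j^*$ with a ghost $\gh$, such that the following hold for every $x\in\Z^d$ as $j\to\infty$. Eventually $x$ is a vertex, joined only to its lattice neighbors and to $\gh$. The lattice couplings at $x$ tend to $\beta_c$, the coupling to $\gh$ is $o(b_j)$, and $G_{H_j^*}(x,\gh)/b_j\to1$. Infinite couplings are allowed far from the origin. A sequence $H_j$ is {\bf subordinate} to $H_j^*$ if it is obtained by lowering couplings, and the coupling of each fixed lattice edge still tends to $\beta_c$.
\end{definition}

The graphs $H_j$ may be damaged in an arbitrary way far from the origin. By uniqueness of the critical Gibbs state, their local correlations converge to those of $\Z^d$ at $\beta_c$. The next lemma says that the damage affects an arm only through its total mass.

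\begin{lemma}\label{lem:onearm}
There are numbers $\alpha_S(x)\in[0,1]$, indexed by finite sets $S$ of lattice edges and by $x\in\Z^d$, with $\alpha_\emptyset\equiv1$, and there is a probability measure $\mathbb Q$ on subsets of $\Z^d$, such that the following holds. For every subordinate sequence, every $r$ and every function $f$ of $\C(0)\cap B_r$,
\begin{align}
G_{H_j\setminus S}(x,\gh)&=\alpha_S(x)\,G_{H_j}(0,\gh)+o(b_j)\,,\label{eq:alpha}\\
\W^{0\gh}_{H_j}[f]&=\mathbb Q[f]\,G_{H_j}(0,\gh)+o(b_j)\,.\label{eq:Q}
\end{align}
Also, the law of $\C(0)\cap B_r$ under $b_j^{-2}\W^{0\gh,0\gh}_{H^*_j}$ has a limit that does not depend on the reference sequence.
\end{lemma}

\begin{proof}
We begin with two observations.

\emph{Local events are determined by correlations.} Let $E$ be a finite set of lattice edges and let $p_E=\av{\exp(-\sum_{ab\in E}J_{ab}\sigma_a\sigma_b)}$. The mass of the event that a current with sources $A$ equals $\mathsf k$ on $E$ is
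\begin{equation}\label{eq:locallaw}
w(\mathsf k)\,p_E\,\av{\sigma_A\sigma_{\partial\mathsf k}}_{H\setminus E}\,.
\end{equation}
The functions $\exp(-\sum_{ab\in S}J_{ab}\sigma_a\sigma_b)$ with $S\subset E$ span all functions of $(\sigma_a\sigma_b)_{ab\in E}$. So for $A=\{x,\gh\}$ the mass \eqref{eq:locallaw} is a linear combination, with convergent coefficients, of the numbers $G_{H_j\setminus S}(x,\gh)$. In particular it is at most $C_Ew(\mathsf k)b_j$. By Griffiths' inequality it is also at most $1+o(1)$ times the corresponding mass in $H_j^*$. The local law of the sourceless current converges.

\emph{The cluster is asymptotically local.} Compare the event $z\in\C(x)$ with the event that $z$ is connected to $x$ or to $\partial B_R$ by lattice edges of $B_R$. If only the first occurs, then a ghost edge in $B_R$ carries current, and this has mass $o(b_j)$. If only the second occurs, then $\C(z)$ contains no source and reaches $\partial B_R$. By conditioning on $\C(z)$, the mass of this event is at most
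$$G(x,\gh)\,\PP[z\lr\partial B_R]\leq G(x,\gh)\sum_{y\in\partial B_R}G(z,y)^2\leq(CR^{3-d}+o(1))\,b_j\,.$$
The same argument applies when both currents have sources.

By these observations it suffices to prove \eqref{eq:alpha}. They also show that for a nonnegative function $f$ of $\C(x)\cap B_r$,
\begin{equation}\label{eq:dominate}
\W^{x\gh}_{H_j}[f]\leq\W^{x\gh}_{H_j^*}[f]+o(b_j)\,.
\end{equation}
Pass to a subsequence along which $q_S(x)=\lim b_j^{-1}G_{H_j\setminus S}(x,\gh)\in[0,1]$ exists for all $S$ and $x$.

Write $G_c=G_{\beta_c}$. Let $a_k$ be the multiple of $\prod_i(1-2^{-k}|u_i|)_+$ with $\sum_ua_k(u)G_c(u)=1$. By \eqref{eq:DP} we have $a_k\leq C4^{-k}$. The function $a_k*G_c$ is positive definite, so it is at most its value $1$ at the origin. Therefore
$$\sum_ua_k(u)G_c(u)\,(a_l*G_c)(u)\leq\min\big(1,\,C4^{-k}(a_l*G_c*G_c)(0)\big)\leq\min(1,C4^{l-k})\,.$$
Let $a$ be the average of $a_k$ over $M<k\leq2M$. Summing the last bound gives $2\sum_ua(u)G_c(u)(a*G_c)(u)\leq1+C/M$. Consider
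$$\mathcal N=\sum_ua(u-x)\mathbf 1_{u\in\C(x)}\,.$$
Under $b_j^{-1}\W^{x\gh}_{H_j^*}$, the total mass and the integral of $\mathcal N$ tend to $1$, by \eqref{eq:switch}. The integral of $\mathcal N^2$ is at most $1+C/M+o(1)$, by \eqref{eq:second}. By Cauchy--Schwarz and \eqref{eq:dominate},
$$\limsup_jb_j^{-1}\W^{x\gh}_{H_j}\big[|\mathcal N-1|\big]\leq CM^{-1/2}\,.$$
The restriction of $\W^{x\gh}_{H_j}$ to the event that both currents vanish on $S$ is $p_S^2\,\W^{x\gh}_{H_j\setminus S}$. We integrate $\mathcal N-1$ over this event and use \eqref{eq:switch}. With $G_{c,S}$ the critical two-point function of $\Z^d\setminus S$, we get
\begin{equation}\label{eq:meanvalue}
\Big|q_S(x)-\sum_ua(u-x)G_{c,S}(x,u)\,q_S(u)\Big|\leq C_SM^{-1/2}\,.
\end{equation}

Take first $S=\emptyset$. The probability kernel $a_kG_c$ is monotone in each $|u_i|$. So its $\ell^1$ distance to its shift by $e_i$ is twice its mass on $\{u_i=0\}$, which is at most $C2^{-k}$. Letting $M\to\infty$ in \eqref{eq:meanvalue} shows that $q_\emptyset$ is a constant $q$.

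For general $S$, \eqref{eq:delete} gives $0\leq q-q_S(u)\leq C_S\Gamma(u)$. So \eqref{eq:meanvalue} shows that $q\sum_ua(u-x)G_{c,S}(x,u)\to q_S(x)$ as $M\to\infty$. For a reference sequence itself we have $q=1$, so the sum converges. Its limit $\alpha_S(x)$ depends only on $S$ and $x$, and \eqref{eq:alpha} follows.
\end{proof}

For a finite vertex set $S$, we write $\alpha_S$ for the value at the set of lattice edges touching $S$. Then $\alpha_S=0$ on $S$, so \eqref{eq:alpha} also holds when vertices are deleted. Clearly $\alpha_S$ decreases in $S$.

\subsection{Proof of Theorem~\ref{thm:energy}}

We argue along an arbitrary sequence with $L\to\infty$, and take $x=0$.

\subsubsection{A reference sequence}

Let $\mu(R)$ be the magnetization at the center of $B_R$ with plus boundary condition, couplings $\beta_c+KL^{-2}$ and field $KL^{-3}$. It decreases in $R$ and is at least $cL^{-3}$. Fix a small $\delta$. By the pigeonhole principle there is $R\in[\delta L,2\delta L]$ with $\mu(R-\sqrt L)/\mu(R+\sqrt L)\to1$. The magnetization in this box at any fixed point lies between these two values. The field is $o(\mu(R))$, since $\chi(\beta_c)=\infty$. So these boxes form a reference sequence, with $b=\mu(R)\leq C/L$ by Lemma~\ref{lem:boundary}(a).

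Let $g=h$ or $g=0$, and add the two ghosts to $H$. If we delete a vertex set that contains exactly one ghost and recedes from the origin, we obtain a subordinate sequence. Hence, by a diagonal argument, \eqref{eq:alpha} and \eqref{eq:Q} hold with error $\eps b$, uniformly over such sets that avoid $B_{r'}$, once $r'$ and $L$ are large enough. Also, by \eqref{eq:V} and \eqref{eq:switch}, for fixed $v$ and $z$ and large $L$,
\begin{equation}\label{eq:visit}
\Vm^v_\ga[1]\leq Cb\,,\qquad\Vm^v_\ga[z\in\C(\ga)]\leq Cb\,\Gamma(v-z)\,,
\end{equation}
and similarly for $\gb$. By conditioning on $\C(\ga)$, we have $\PP[z\in\C(\gb)\mid\ga\nlr\gb]\leq Cb^2$. So \eqref{eq:alpha} with $S=\emptyset$, \eqref{eq:V} and \eqref{eq:twoghost} give, for every fixed $v$,
\begin{equation}\label{eq:flat}
m_h(v)=m_h(0)+o(1/L)\,.
\end{equation}

\subsubsection{Separating the two arms}

We write $X\simeq Y$ if $(X-Y)/b^2$ vanishes when we let $L\to\infty$, $r'\to\infty$, $|v|\to\infty$ and $r\to\infty$, in this order. Let $\C^{\rm in}=\C(\ga)\cap B_r$ and $\C^{\rm out}=\C(\ga)\setminus B_{r'}$, and let $f_r=\alpha_{\C^{\rm in}}(y)$. Then
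\begin{align*}
t(0,y)&\simeq\Vm^0_\ga\big[G_{H\setminus(\C^{\rm in}\cup\C^{\rm out})}(y,\gb)\big]\simeq\Vm^0_\ga\big[f_r\,G_{H\setminus\C^{\rm out}}(v,\gb)\big]\simeq\Vm^0_\ga\big[f_r\,G_{H\setminus\C(\ga)}(v,\gb)\big]\,.
\end{align*}
Indeed, by \eqref{eq:delete} and \eqref{eq:visit}, the first error is at most $Cb^2\sum_{|z|>r}\Gamma(y-z)\Gamma(z)$ and the third is at most $Cb^2\,\Gamma*\Gamma(v)$. The second step is \eqref{eq:alpha} in $H\setminus\C^{\rm out}$, applied at $y$ and at $v$.

By \eqref{eq:twoorders} the last expression equals $\Vm^v_\gb[\W^{0\ga}_{H\setminus\C(\gb)}[f_r]]$. By \eqref{eq:visit}, the event that $\C(\gb)$ meets a fixed box has mass at most $C\Gamma(v)b$, with $C$ depending on the box. So \eqref{eq:Q} gives
$$t(0,y)\simeq\mathbb Q[f_r]\,\Vm^v_\gb\big[G_{H\setminus\C(\gb)}(0,\ga)\big]=\mathbb Q[f_r]\,t(0,v)\,.$$
The numbers $\mathbb Q[f_r]$ decrease to a limit $\kappa$. By symmetry $\kappa$ is the same for all neighbors $y$. Exchanging the ghosts gives $t(y,0)\simeq\kappa\,t(v,0)$. We insert both estimates into \eqref{eq:twoghost} and subtract the cases $g=h$ and $g=0$. This yields
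\begin{equation}\label{eq:separate}
\av{\sigma_0\sigma_y}_h-\av{\sigma_0\sigma_y}_0\simeq\kappa\big(\av{\sigma_0\sigma_v}_h-\av{\sigma_0\sigma_v}_0\big)=\kappa\big(m_h(0)m_h(v)+\Cov_h(0,v)-G_H(0,v)\big)\,,
\end{equation}
where $H$ is again the graph without ghosts.

\subsubsection{Distant spins}

Let $H'$ be the restriction of $H$ to $B_{3\delta L}$, where $m_{|h|}\leq C/L$. By \eqref{eq:DSS} and Lemma~\ref{lem:sandwich},
$$0\leq G_H(0,v)-\Cov_h(0,v)\leq G_H(0,v)-G_{H'}(0,v)+CL^{-2}\,\Gamma*\Gamma(v)\,.$$
We claim that $G_H(0,v)-G_{H'}(0,v)=o(L^{-2})$. Lower the couplings in $B_{5\delta L}\setminus B_{\delta L}$ to $\beta_c-L^{-3/2}$. By \eqref{eq:simon} this changes $G_H(0,v)$ by at most $CL^{-3/2}L^{4-d}\leq CL^{-5/2}$. By Lemma~\ref{lem:boundary}(b), the two-point function between $0$ and $\partial B_{3\delta L}$ is now at most $Ce^{-cL^{1/4}}$. So by \eqref{eq:delete}, deleting $\partial B_{3\delta L}$ has a negligible effect. This proves the claim. Together with \eqref{eq:flat} and \eqref{eq:separate}, it proves the theorem with $\cB=2d\kappa$. \qed

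\subsection{Proof of \eqref{eq:cubic}}

By Lemma~\ref{lem:sandwich} we have $m=(1+o(1))\chi h$ in this regime. So it suffices to show that
\begin{equation}\label{eq:goalcubic}
\frac{\chi-\partial_hm}{\chi^2m^2}
\end{equation}
has a limit, which we call $3\cC$, as $\beta\uparrow\beta_c$ and $\chi m^2\to0$; then we integrate over $h$. Take such a sequence. We replace $\Z^d$ by tori $\T_j$, so large that \eqref{eq:goalcubic} changes by $o(1)$ and their two-point functions $G$ are at most $C\Gamma$. With the field $h$, or with any smaller positive field, these tori form a reference sequence.

For a vertex set $S$ let $X(S)=\sum_{x,y}G_{\T_j\setminus S}(x,y)$. By \eqref{eq:ghost}, $V(\chi-\partial_hm)=\PP[X(\emptyset)-X(\C(\gh))]$. Give the vertices independent uniform labels, and delete the vertices of $\C(\gh)$ in the order of their labels. By translation invariance and \eqref{eq:switch}, the ratio \eqref{eq:goalcubic} is the expectation of
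$$I(S_j)=\chi^{-2}\big(X(S_j)-X(S_j\cup\{0\})\big)\,.$$
Here $S_j$ is the set of lattice vertices of $\C(0)$ with smaller label than the origin, under the probability measure $m^{-2}\W^{0\gh,0\gh}$. By \eqref{eq:delete} we have $0\leq I\leq1$.

By Lemma~\ref{lem:onearm}, $S_j$ converges locally in law to a set $S$ whose law does not depend on the sequence. By \eqref{eq:second} and \eqref{eq:DSS}, the probability that $z\in S_j$ is at most $2G(0,z)+2m^2$. Hence the expectation of $\sum_{z\in S_j\setminus B_r}G(0,z)$ is at most $Cr^{4-d}+2\chi m^2$. By Skorokhod's theorem, along a subsequence we may assume that almost surely
\begin{equation}\label{eq:sparse}
S_j\to S\text{ locally}\,,\qquad\lim_{r\to\infty}\limsup_j\sum_{z\in S_j\setminus B_r}G(0,z)=0\,.
\end{equation}
It remains to show that under \eqref{eq:sparse}, $I(S_j)$ converges to a function of $S$.

Delete the edges at the origin one at a time. The last step, deleting an isolated vertex, changes $X$ by $1$, which is negligible. Suppose that the current graph is $H=\T_j\setminus(S_j\cup E)$, with $E$ a finite edge set, and that we delete the edge $0v$. The change in $X$ is $\tanh\beta/(1-\av{\sigma_0\sigma_v}\tanh\beta)$ times the covariance of $\sigma_0\sigma_v$ with the squared total spin. By switching, this covariance is
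\begin{equation}\label{eq:cov}
2\sum_x\W_H^{0x}\big[\chi_{H\setminus\C(0)}(v)\big]\,,\qquad\text{where }\chi_H(v)=\sum_yG_H(v,y)\,.
\end{equation}

Local correlations in $H$ converge to those of the unique critical state on $\Z^d\setminus(S\cup E)$. Apply \eqref{eq:alpha} with a field so small that the magnetization is linear in it. This shows that deleting a fixed finite set $S'$ from $\T_j$ multiplies the susceptibility at $z$ by $\alpha_{S'}(z)+o(1)$. So by \eqref{eq:delete} and \eqref{eq:sparse}, for every $z$ and every finite edge set $E'$,
$$\chi_{H\setminus E'}(z)/\chi\longrightarrow\lim_{r\to\infty}\alpha_{E\cup E'\cup(S\cap B_r)}(z)\,.$$
The two observations in the proof of Lemma~\ref{lem:onearm} apply to $\chi^{-1}\sum_x\W_H^{0x}$, with the distant source $x$ in place of the ghost. They show that the distribution of $\C(0)\cap B_r$ under this measure converges to a limit determined by $S$. Finally, by \eqref{eq:delete} and \eqref{eq:switch}, replacing $\C(0)$ by $\C(0)\cap B_r$ in \eqref{eq:cov} costs at most $C\chi^2r^{4-d}$. So \eqref{eq:cov} divided by $\chi^2$ converges to a function of $S$, as required. \qed

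\section{Correlation estimates}\label{sec:estimates}

\subsection{Proof of Lemma~\ref{lem:delete}}

Let $\C$ be the union of the clusters that meet $S$. Then $\W^{xy}[x\nlr S]=\PP[G_{H\setminus\C}(x,y)]\leq G_{H\setminus S}(x,y)$. So \eqref{eq:delete} follows from \eqref{eq:switch} and a union bound.

For \eqref{eq:simon}, split each edge into an edge of $H'$ and a parallel edge with coupling $J-J'$. Take $\cur_1$ on $H$ with sources $x,y$ and a sourceless $\cur_2$ on $H'$, and consider connections inside $H'$. By the switching lemma, $G_H(x,y)-G_{H'}(x,y)$ is the mass of $\{x\nlr y\}$. On this event some parallel edge $ab$ with $a\lr x$ carries current. Removing one unit of this current produces a factor of at most $J_{ab}-J'_{ab}$ and adds the sources $a,b$. Switching between $x$ and $a$ then gives $G_{H'}(x,a)G_H(b,y)$. \qed

\subsection{Proof of Lemma~\ref{lem:sandwich}}

For $h\geq0$ the lemma follows from \eqref{eq:ghost}, the bound $G_{H\setminus\C}\geq G_{H'\setminus\C}$ and \eqref{eq:delete}. So it suffices to show that $\Cov_h\geq\Cov_{|h|}$.

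We use the duplicated variables of Percus and Lebowitz. Take two independent samples $\sigma,\sigma'$ and let $A$ be the set where they agree. The probability of $A$ is proportional to $Z_A(2h)Z_{A^c}(0)$, where both factors have couplings $2J$. Moreover $\Cov_h(x,y)=2\E_h[G_{A^c}(x,y)]$, and $G_{A^c}(x,y)$ decreases in $A$.

For the field $|h|$, Griffiths' inequality shows that the law of $A$ satisfies the FKG lattice condition. The density of the law for $h$ with respect to the law for $|h|$ is proportional to $Z_A(2h)/Z_A(2|h|)$. This ratio also decreases in $A$. Indeed, adding an isolated vertex does not change it, and raising a coupling decreases it by Ginibre's inequality. The FKG inequality concludes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:boundary}}

We use the following consequence of the GHS inequality. In a nonnegative field,
\begin{equation}\label{eq:GHS}
\partial m(0)/\partial J_{ab}\leq G_H(0,a)m(b)+G_H(0,b)m(a)\,.
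\end{equation}

(a) For $x,y\in B_R$ we have $\sum_{z\in B_R}\Gamma(x-z)\Gamma(z-y)\leq CR^2\Gamma(x-y)$. So by \eqref{eq:simon} with $J'=\min(J,\beta_c)$, the maximum $Q$ of $G_{B_R}(x,y)/\Gamma(x-y)$ satisfies $Q\leq C+CcQ$. This gives the first bound when $c$ is small.

For the second it suffices to consider the plus boundary condition, couplings $\beta_c+cR^{-2}$ and field $R^{-3}$. Let $\mu(k)$ be the magnetization at the center of $B_k$ with these parameters. In $B_{2k+2}$, lower the couplings touching $B_k$ to $\beta_c$ and the field in $B_k$ to $0$. By \eqref{eq:onearm} the magnetization at $0$ becomes at most $C/k$. So by \eqref{eq:GHS} and the first bound, for $2k+2\leq R$,
$$\mu(2k+2)\leq C/k+Cc\,\mu(k)+Ck^2R^{-3}\,.$$
For small $c$, induction and monotonicity give $\mu(k)\leq C/k$.

(b) By \eqref{eq:onearm} we may assume that $\delta R^2$ is large. For $k\geq0$ let $\Omega_k$ be the set of vertices within distance $2^{-k}R/4$ of $\partial B_{R/2}$. Let $H_0$ be $B_R$ at $\beta_c-\delta$. Obtain $H_{k}$ from $H_{k-1}$ by lowering the couplings inside $\Omega_k$ to $(\beta_c-8^k\delta)_+$. We stop when they reach $0$. At that point $\Omega_k$ has width at least $c\delta^{1/3}R$, so the origin is cut off from the boundary.

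Let $g_k=G_{\beta_c-8^k\delta}$. For $a\in\Omega_{k+1}$, \eqref{eq:simon} gives
$$G_{H_k}(a,0)\leq g_k(a)+8^k\delta\sum_{bb'}g_k(a-b)\,G_{\beta_c-\delta}(b')\,,$$
where the sum is over oriented edges that are not inside $\Omega_k$. In every term $g_k$ is evaluated at distance at least $c2^{-k}R$. So \eqref{eq:DP} gives
$$\sum_{a\in\Omega_{k+1}}G_{H_k}(a,0)\leq C\delta^{-1}\exp(-c2^{k/2}\sqrt\delta R)\,.$$
The magnetization on $\Omega_0$ is at most $C/R$. By \eqref{eq:GHS}, passing from $H_k$ to $H_{k+1}$ changes the magnetization at $0$ by at most $C8^kR^{-1}\exp(-c2^{k/2}\sqrt\delta R)$. We sum over $k$. \qed

\subsection{Proof of Lemma~\ref{lem:cut}}

For $k=1,2,\ldots$ lower the couplings within distance $2^{-k}wL$ of $\Sigma$ to $(\beta_c-8^kTL^{-2})_+$, until they reach $0$. The last region has width of order $L^{1/3}$, so it contains all edges meeting $\Sigma$. Step $k$ changes at most $C2^{-k}wLR^{d-1}$ couplings, each by at most $8^kTL^{-2}$. By Lemma~\ref{lem:boundary}(b), during this step the endpoints of these edges satisfy
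$$m_{|h|}\leq C2^k(wL)^{-1}\exp(-c2^{k/2}w\sqrt T)\,.$$
By \eqref{eq:crude}, the total change in $\log(Z(h)/Z(0))$ is at most
$$Cw^{-3}L^{-3}R^{d-1}\sum_{k\geq1}16^kw^2T\exp(-c2^{k/2}w\sqrt T)\,,$$
which gives the lemma. \qed

\begin{thebibliography}{99}\small

\bibitem{Aiz} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86 (1982).

\bibitem{ADC} M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models. \emph{Ann. of Math.} 194 (2021).

\bibitem{AF} M. Aizenman and R. Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44 (1986).

\bibitem{ABCP} G. Alberti, G. Bellettini, M. Cassandro and E. Presutti. Surface tension in Ising systems with Kac potentials. \emph{J. Stat. Phys.} 82 (1996).

\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

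\bibitem{BN} A. Blanc-Renaudie and A. Nachmias. Critical percolation on the discrete torus in high dimensions. arXiv:2512.19672.

\bibitem{Bod} T. Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207 (1999).

\bibitem{BLP} J. Bricmont, J. L. Lebowitz and C.-E. Pfister. On the surface tension of lattice systems. \emph{Ann. New York Acad. Sci.} 337 (1980).

\bibitem{CM} R. Cerf and R. J. Messikh. On the 2D Ising Wulff crystal near criticality. \emph{Ann. Probab.} 38 (2010).

\bibitem{CP} R. Cerf and \'A. Pisztora. On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28 (2000).

\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023).

\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

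\bibitem{DP} H. Duminil-Copin and R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406 (2025). arXiv:2404.05700.

\bibitem{DE} P. Dupuis and R. S. Ellis. \emph{A Weak Convergence Approach to the Theory of Large Deviations}. Wiley, 1997.

\bibitem{EGPS} D. van Engelenburg, C. Garban, R. Panis and F. Severo. One-arm exponents of the high-dimensional Ising model. arXiv preprint, 2025.

\bibitem{FV} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{Fro} J. Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions. \emph{Nuclear Phys. B} 200 (1982).

\bibitem{LPe} J. L. Lebowitz and O. Penrose. Rigorous treatment of the van der Waals--Maxwell theory of the liquid-vapor transition. \emph{J. Math. Phys.} 7 (1966).

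\bibitem{LPf} J. L. Lebowitz and C.-E. Pfister. Surface tension and phase coexistence. \emph{Phys. Rev. Lett.} 46 (1981).

\bibitem{LPS} Y. Liu, R. Panis and G. Slade. The torus plateau for the high-dimensional Ising model. arXiv:2405.17353.

\bibitem{MMR} A. Messager, S. Miracle-Sol\'e and J. Ruiz. Convexity properties of the surface tension and equilibrium crystals. \emph{J. Stat. Phys.} 67 (1992).

\bibitem{Mod} L. Modica. The gradient theory of phase transitions and the minimal interface criterion. \emph{Arch. Rational Mech. Anal.} 98 (1987).

\bibitem{Pan24} R. Panis. The incipient infinite cluster of the FK-Ising model in dimensions $d\geq3$ and the susceptibility of the high-dimensional Ising model. arXiv preprint, 2024.

\bibitem{Pan26} R. Panis. Mass scaling of the near-critical Ising model in dimensions $d\geq4$. arXiv:2608.24868.

\bibitem{Park} J. Park. Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\geq4$. arXiv:2511.06321.

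\end{thebibliography}

\end{document}
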